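\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IH}{\mathbb{H}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\td}[1]{\widetilde{#1}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\inj}{inj}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem*{Claim}{Claim}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}

\title[A short proof of Bamler's curvature bound]{Long-time behavior of 3 dimensional Ricci flow\\A short proof of Bamler's curvature bound}
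\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Bamler proved that a 3 dimensional Ricci flow with sufficiently precise surgery has only finitely many surgeries, and that its curvature is $O(t^{-1})$. We give a short proof, starting from Perelman's estimates on closed manifolds. It needs no decomposition of the thin part and no combinatorial analysis of simplicial complexes.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\subsection{Statement of the main result}
This paper gives a new proof of a theorem of Bamler \cite[Theorem 1.1]{Bam0}, which had been conjectured by Perelman. Informally:
\begin{quote}
\textit{On a closed orientable $3$-manifold, the Ricci flow needs only finitely many surgeries. After the last one, its curvature decays at least as fast as $t^{-1}$.}
\end{quote}

Perelman \cite{Per1,Per2,Per3} constructed the flow with surgery and divided its late time-slices into an almost hyperbolic thick part and a locally collapsed thin part. This suffices for geometrization, but it does not bound the curvature of the thin part. Bamler obtained that bound in the four papers \cite{BamA,BamB,BamC,BamD}, which fill almost 300 pages. I know of no other proof. Lott's recent work on the flat, Nil and Sol cases \cite{Lott} takes the bound as an input.

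We use the definitions of \cite[Section 2]{BamA}. The properties that matter here are recalled in subsection \ref{subsec:surgery}.

\begin{Theorem}[Bamler]\label{Thm:main}
For each surgery model there is a continuous function $\delta:[0,\infty)\to(0,1)$ with the following property. Suppose that $\MM$ is a 3 dimensional Ricci flow with surgery on $[0,T_0)$, $T_0\le\infty$, with normalized initial conditions and $\delta(t)$-precise cutoff. Then the number of surgeries is finite, and for some $T,C<\infty$ we have $|{\Rm_t}|<Ct^{-1}$ on $\MM(t)$ whenever $t\ge T$.
\end{Theorem}

Rescaling and passing to the orientation cover gives the following special case.

\begin{Corollary}
A smooth Ricci flow $(g_t)_{t\ge0}$ on a closed $3$-manifold satisfies $|{\Rm_t}|<C(t+1)^{-1}$ for some $C<\infty$.
\end{Corollary}

The description of the geometry at large times in \cite[Theorem 1.4]{Bam0} is not treated here.

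\subsection{Outline of the proof}
It suffices to consider an aspherical component $M$. Let $\iota(x,t)$ be the largest scale at which the universal cover $\td M$ has bounded geometry near a lift of $x$. We show that $\iota/\sqrt t$ cannot become arbitrarily small at late times.

A covering argument produces a connected set $P$ on which $\iota\ge w_0\sqrt t$ and which lies in no solid torus. Suppose that $\iota/\sqrt t$ is extremely small at some point $q$. Join $P$ to $q$ by a minimizing segment, and stop at a point $x$ where $\iota/\sqrt t$ equals a small but fixed number. Perelman's estimates apply to $\td M$ at $x$. A blow-up of $\td M$ at $x$ contains a line and has a non-compact group of symmetries transverse to it, so it is the flat $\IR^2\times S^1$. Hence $M$ looks like a thin tube $T^2\times I$ near $x$, and this tube cuts off a long solid torus.

By Perelman's entropy, the solid torus was already long a little earlier. So at that time, too, a long segment passes by $x$, and the same reasoning applies. Iterating, we follow the tube back to time $\alpha t$ for any given $\alpha>0$. On the other hand, an area bound for the $2$-skeleton of $M$ yields a compressing disk of controlled area. Hamilton's estimate for minimal disks then limits the lifetime of the tube, a contradiction. Torus bundles need a separate argument, which takes place at a single time.

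The general plan is Bamler's: work in the universal cover, follow long solid tori backwards in time, and finish with Hamilton's disk argument \cite{Ham}. Proposition \ref{Prop:skeleton} and the length penalty in its proof come from \cite{BamB}. Proposition \ref{Prop:compress} and the use of self-covers of torus bundles are modeled on \cite{BamC,BamD}. Lemma \ref{Lem:bcbd}, the Claim in Lemma \ref{Lem:gate} and the estimate (\ref{eq:uniform}) play the roles of Results IV, VI and VII of \cite{BamA}. All of these are proved below, and no result of those four papers is assumed. The savings are the following.
\begin{itemize}[leftmargin=*]
\item We look only along one segment, and only where $\td M$ is non-collapsed. So we need neither the decomposition of the thin part into good and bad pieces, nor versions of Perelman's estimates for non-compact manifolds, manifolds with boundary or local covers.
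\item The combinatorial arguments of \cite{BamC} are replaced by the coarea formula for distance spheres, using a theorem of Kapovich and Leeb.
\item We move the edges of the $2$-skeleton by their curvature, as Perelman moves loops in \cite{Per3}. This avoids the analysis in \cite{BamB} of how minimal faces meet along an edge.
\end{itemize}

\subsection{Structure of the paper}
Section \ref{sec:prelim} states the results that we quote. Section \ref{sec:area} contains the area estimates. Section \ref{sec:static} finds the tubes and section \ref{sec:back} follows them backwards in time. Section \ref{sec:proof} proves the theorem.

\section{Preliminaries}\label{sec:prelim}
We write $|{\Rm}|$ for the largest absolute value of a sectional curvature, and $P(x,t,r,-\Delta t)$ for the parabolic neighborhood $B(x,t,r)\times[t-\Delta t,t]$. We use Shi's estimates and volume comparison freely, as well as the injectivity radius estimate of Cheeger, Gromov and Taylor.

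\subsection{Ricci flows with surgery}\label{subsec:surgery}
Precise cutoff \cite[Definition 2.11]{BamA} includes the following properties.
\begin{enumerate}[label=(S\arabic*)]
\item Hamilton--Ivey pinching holds. In particular $\scal\ge-\frac3{2t}$, and smooth blow-up limits at scales $o(\sqrt t)$ have $\sec\ge0$.
\item Surgeries take place at necks of radius $O(\delta(t)\sqrt t)$.
\item Suppose that a surgery is trivial, i.e.\ it replaces a ball by a cap. Then for every $\chi>0$, at times shortly before the surgery, there is a $(1+\chi)$-Lipschitz map from the ball to the cap that is the identity on the boundary.\footnote{The definition words this for a discarded ball. Following \cite{Bam0}, where all surgeries on an aspherical manifold count as trivial, we apply it to every ball that is cut off. Perelman's surgeries have this property.}
\end{enumerate}
We choose $\delta(t)$ so small that the results of \cite{Per2} apply, and so that $\delta(t)\to0$. Surgery times do not accumulate, so we may assume that $T_0=\infty$.

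After some time, every component is aspherical or has finite fundamental group, and the finitely many aspherical components persist with unchanged topology. This follows from the prime decomposition and the disappearance of $\pi_2$ \cite[Section 18.2]{MT}. A component with finite fundamental group becomes extinct in finite time \cite{Per3,CM,MT}. So it suffices to prove:

\begin{Proposition}\label{Prop:main}
On each aspherical component $(M,g_t)$ we have
\[ \limsup_{t\to\infty}\ t\max_M|{\Rm_t}|<\infty. \]
\end{Proposition}

Indeed, by (S2) the aspherical components then have no late surgeries. So they stop splitting off spheres, and all other components become extinct.

From now on we fix $M$. It is irreducible and $\Gamma=\pi_1(M)$ is torsion-free. By \emph{the group of} a connected subset we mean the image of its fundamental group in $\Gamma$. A compressible torus in $M$ either lies in a ball or bounds a solid torus. Hence an embedded torus with infinite cyclic group bounds a $\pi_1$-injective solid torus.

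\subsection{Perelman's long-time estimates}
The following results are from \cite{Per2}; see \cite{KL} for detailed proofs. In (P1)--(P3), the constants and the meaning of ``large $t$'' depend only on the named parameters, and not on the flow.
\begin{enumerate}[label=(P\arabic*)]
\item \cite[6.8]{Per2} For $v>0$ there are $\bar r,\tau,K>0$ such that the following holds for each $w>0$ and large $t$. If $w\sqrt t\le r\le\bar r\sqrt t$ and $B(x,t,r)$ has $\sec\ge-r^{-2}$ and volume $\ge vr^3$, then $P(x,t,r/4,-\tau r^2)$ is non-singular and $|{\Rm}|\le Kr^{-2}$ on it.
\item \cite[7.3]{Per2} For $v>0$ there is $\bar\rho>0$ such that the following holds for large $t$. If $\vol B(x,t,r)\ge vr^3$ for all $r\le\sqrt t$, then $\sec\ge-(\bar\rho^2t)^{-1}$ on $B(x,t,\bar\rho\sqrt t)$.
\item \cite[6.3(b)]{Per2} For $D<\infty$ there is $K<\infty$ such that the following holds for large $t$. Suppose that $2r^2<t$, that $P(x,t,r,-r^2)$ is non-singular with $|{\Rm}|\le r^{-2}$, and that $\vol B(x,t,r)\ge r^3/D$. Then each point of $B(x,t,Dr)$ with $|{\Rm}|\ge Kr^{-2}$ has a canonical neighborhood.
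\item \cite[7.2, 7.3]{Per2}, \cite[Sections 90, 91]{KL} Suppose that $t_i\to\infty$ and that in $(M,t_i^{-1}g_{t_i})$ the balls of some fixed radius around $x_i$ have bounded curvature and volume bounded below. Then these pointed manifolds subconverge to a complete manifold of finite volume and curvature $-\frac14$, whose fundamental group injects into $\Gamma$.
\end{enumerate}
In an aspherical component, a canonical neighborhood of $y$ is a $10^{-3}$-neck, or a cap ending in such a neck. Its curvature is comparable to $|{\Rm}|(y)$ and its size to $|{\Rm}|^{-1/2}(y)$.

Statements (P1)--(P3) also hold in $\td M$. To see this, note that $M$ is a connected summand of a component of every earlier time-slice. So a finite cover of $M$ extends to a finite cover of the flow, which again has normalized initial conditions and $\delta(t)$-precise cutoff. Since $\Gamma$ is residually finite (by \cite{Hem} and geometrization), we can choose the cover so that its non-contractible loops at a given time are as long as we like.

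\begin{Definition}
Let $\iota(x,t)$ be the supremum of all $r\le\sqrt t$ such that $|{\Rm}|\le r^{-2}$ and $\inj_{\td M}\ge r$ on the ball $B(\td x,t,r)\subset\td M$, where $\td x$ is a lift of $x$.
\end{Definition}

This function is $1$-Lipschitz in $x$, and it is continuous in $t$ away from the surgery regions. By (P1) there is a universal $c_0>0$ with the following property. If $\iota=\iota(x,t)\ge w\sqrt t$ and $t$ is large depending on $w$, then
\begin{equation}\label{eq:parabolic}
P(x,t,c_0\iota,-(c_0\iota)^2)\ \text{is non-singular and}\ |{\Rm}|\le(c_0\iota)^{-2}\ \text{on it.}
\end{equation}
So a lower bound on $\iota$ also bounds the derivatives of the curvature.

\subsection{Results from geometry and topology}
We need the theory of collapse only with bounded curvature.

\begin{Theorem}[\cite{Fuk,CFG}]\label{Thm:collapse}
Let $(M_k,x_k)$ be closed orientable Riemannian $3$-manifolds. Suppose that the curvature and each of its derivatives are uniformly bounded at each bounded distance from $x_k$, and that $(M_k,x_k)$ converges in the Gromov--Hausdorff sense to a non-compact space $X$. Then $\dim X\in\{1,2,3\}$, and the following holds for large $k$.
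\begin{enumerate}[label=(\alph*)]
\item If $\dim X=2$, then $X$ contains a smooth Riemannian disk over which $M_k$ is a circle bundle, with uniformly Lipschitz projection.
\item If $\dim X=1$, then $X$ is a line or a half-line. Over a compact interval $I$ in its interior, $M_k$ is a product $T^2\times I$. There the metric is $o(1)$-close in $C^\infty$ to a $T^2$-invariant metric $dz^2+G_k(z)$ whose tori have diameter $o(1)$. On the universal cover $\IR^2\times I$, in suitable linear coordinates, the metrics subconverge smoothly to a metric $dz^2+G(z)$. Over an interval containing the endpoint, $M_k$ is a solid torus or a twisted interval bundle over the Klein bottle.
\end{enumerate}
\end{Theorem}

The next result is Nabutovsky's refinement of a theorem of Guth.

\begin{Theorem}[\cite{Nab}]\label{Thm:Nab}
Suppose that every point of a closed Riemannian $3$-manifold is the center of a ball of some radius $r\le1$ and volume $<r^3/3$. Then the manifold has an open cover of multiplicity at most $3$ by sets that lie in balls of radius $1$.
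\end{Theorem}

Finally, we record a consequence of geometrization. Fix a reference metric on $M$.

\begin{Lemma}\label{Lem:Hadamard}
Suppose that no finite cover of $M$ is a torus bundle over a circle. Then $\td M$ is bilipschitz to a Hadamard manifold. Moreover, there is $c>0$ such that $d(y,\gamma^ky)\ge c|k|$ for all $y\in\td M$, $k\in\IZ$ and $\gamma\in\Gamma\setminus\{1\}$.
\end{Lemma}

\begin{proof}
By subadditivity, the second claim is a lower bound for the stable length $\lim d(y,\gamma^ky)/k$, and it can be checked in a finite cover. Both claims are clear if $M$ has a metric with $\sec\le0$.

The metric $y^{-2}(dx^2+dy^2)+(d\theta+y^{-1}dx)^2$ of $\td{SL}_2$ is bilipschitz to that of $\IH^2\times\IR$. A closed manifold with this geometry is finitely covered by a circle bundle over a hyperbolic surface. There each $\gamma$ is a power of the fiber, or translates $\IH^2$ by at least the systole of the surface.

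In the remaining case the geometric decomposition of $M$ is non-trivial. By \cite[Theorem 1.1]{KaL} there is a bilipschitz homeomorphism from $\td M$ to the universal cover of a closed $3$-manifold with $\sec\le0$, and it preserves the decompositions. In the latter cover the pieces can be taken convex, so the groups of the pieces of $M$ are undistorted. Each piece has a metric with $\sec\le0$ and totally geodesic boundary \cite{Leeb}. This bounds the stable length from below if $\gamma^2$ is conjugate into a piece. Any other $\gamma$ translates the Bass--Serre tree by at least one edge, which again gives a lower bound.
\end{proof}

\section{Area estimates}\label{sec:area}
\subsection{Disks}
For a contractible loop $\gamma$, let $\cA_t(\gamma)$ be the infimum of the time-$t$ areas of Lipschitz disks spanning it. The next estimate is due to Hamilton \cite{Ham} and Perelman \cite{Per3}.

\begin{Lemma}\label{Lem:disk}
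On a time-interval without surgeries, let $\gamma_t$ be contractible, piecewise $C^{1,1}$ immersed loops with $m$ corners. Suppose that they depend smoothly on $t$ and are stationary near the corners. Let $k$ be the curvature vector. Then, in the integrated sense,
\[ \frac d{dt}\cA_t(\gamma_t)\le\frac3{4t}\cA_t(\gamma_t)+(m-2)\pi+\int_{\gamma_t}|k-\partial_t\gamma_t|. \]
\end{Lemma}

\begin{proof}
The function $\cA_t$ is continuous under uniform convergence of loops of bounded length. Rounding a corner adds at most $\pi+o(1)$ to the integral. So by approximation and general position we may assume that $m=0$, that the family is smooth, and that $\gamma_t$ is embedded for all but finitely many $t$. Note that $\cA_t(\gamma_t)$ is Lipschitz in $t$.

An embedded $\gamma_t$ bounds a disk of least area \cite{Mor}. It is smooth up to the boundary and has finitely many branch points \cite{HH}. Let $\nu$ be its inward conormal. As the metric and the boundary vary, its area changes at the rate
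\[ -\int_{D^2}\big(\tfrac12\scal+\sec\big)-\int_{\gamma_t}\langle\partial_t\gamma_t,\nu\rangle, \]
where $\sec$ is evaluated on the tangent planes. By minimality, $\sec$ is at least the Gauss curvature. The Gauss--Bonnet formula, in which branch points have the favorable sign, gives $\int\sec\ge2\pi-\int\langle k,\nu\rangle$. Now use (S1).
\end{proof}

\subsection{The 2-skeleton}
Let $V$ be the $2$-skeleton of a smooth triangulation of $M$, and let $N$ be the number of its triangles.

\begin{Proposition}\label{Prop:skeleton}
For large $t$ there is a Lipschitz map $f:V\to M$, homotopic to the inclusion, with $\area_tf<13Nt$.
\end{Proposition}

\begin{proof}
Let $a(t)$ be the infimal area of such maps. We show that
\[ t^{-3/4}\big(a(t)-4\pi Nt\big) \]
is non-increasing. By (S3) it does not jump up at surgery times. So consider an interval $[t_1,t_2]$ without surgeries, on which $|{\Ric}|\le C$. Fix $\lambda>0$ and a map $f$ that is injective on the vertices and almost realizes $a(t_1)$. Set
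\[ \Phi(t)=\min_c\Big(\sum_{\Delta}\cA_t(c|_{\partial\Delta})+\lambda e^{-Ct}\,\text{length}_t(c)\Big). \]
Here $\Delta$ runs over the triangles, and $c$ over the maps of the $1$-skeleton that are homotopic to $f$ relative to the vertices. The minimum exists by Arzel\`a--Ascoli, and $\Phi$ is Lipschitz. Since $\pi_2(M)=0$, we have $a\le\Phi$.

Let $c$ be a minimizer at time $t$, with edges parameterized by arclength. Let $Y$ be a Lipschitz vector field along $c$ that vanishes at the vertices. Replacing $c$ by $\exp(hY)$ changes each $\cA_t$ by at most $|h|\int|Y|+O(h^2)$. By minimality, $|\int\langle c',\nabla_{c'}Y\rangle|\le C'\int|Y|$ for some $C'$ independent of $Y$. So the edges are $C^{1,1}$.

Now choose $Y$ of class $C^{1,1}$, vanishing near the vertices and close to $k$ in $L^1$. Use $\exp(hY)$ as a competitor at time $t+h$. The derivative of the length term at $h=0$ is at most $-\lambda e^{-Ct}\int\langle k,Y\rangle$. Apply Lemma \ref{Lem:disk} with $m=3$ to each triangle and let $Y\to k$. We obtain, for the upper right derivative,
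\[ \Phi'(t)\le\frac3{4t}\Phi(t)+\pi N. \]
Integrate this, let $\lambda\to0$, and then let $\area_{t_1}f\to a(t_1)$.
\end{proof}

\subsection{Compressing domains}

\begin{Proposition}\label{Prop:compress}
Suppose that no finite cover of $M$ is a torus bundle. Then there is $A<\infty$ such that the following holds for large $t$. Let $S\subset M$ be a $\pi_1$-injective solid torus. Let $T^2\times[0,L]$ be a region in its interior that is parallel to $\partial S$, and whose second coordinate satisfies $|\nabla z|_t\le2$.

Then there are $z_0\in[0,L]$, a compact connected planar domain $\Omega$ and a smooth map $u:\Omega\to M$ of area $\le At$ such that:
\begin{enumerate}[label=(\alph*)]
\item $u|_{\partial\Omega}$ lies in $T^2\times\{z_0\}$ and has length $\le2At/L$,
\item exactly one boundary circle is non-contractible in $T^2\times\{z_0\}$.
\end{enumerate}
\end{Proposition}

\begin{proof}
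Constants $C$ depend only on $M$, its triangulation and the reference metric. We use the reference metric in the domain and $g_t$ in the target.

First extend the map $f$ of Proposition \ref{Prop:skeleton} to a Lipschitz map $F:M\to M$. In each $3$-simplex, take a concentric copy scaled by a small factor $\chi$. Outside the copy, compose $f$ with the radial projection. Inside, use a rescaling of some fixed extension; this contributes $O(\chi)$ to the integral below. For small $\chi$ we get
\[ \int_M|\Lambda^2dF|\le Ct. \]
Since $M$ is aspherical, $F$ is homotopic to the identity. So it has a $\Gamma$-equivariant lift $\td F$, which is proper and of degree one.

Let $\td S\approx D^2\times\IR$ be a component of the preimage of $S$, and let $\langle\gamma\rangle$ be its stabilizer. Two points of $\td F^{-1}(\td S)$ with the same image in $M$ differ by a power of $\gamma$. So by Lemma \ref{Lem:Hadamard}, the part of $\td F^{-1}(\td S)$ in a ball of radius $R\ge1$ projects to $M$ with multiplicity at most $CR$.

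Let $\phi:X\to\td M$ be a bilipschitz map from a Hadamard manifold. Let $u_\rho$ be the restriction of $\td F\circ\phi$ to the sphere of radius $\rho$ around a fixed point. The coarea formula gives
\[ \int_0^R\area_t\big(u_\rho|_{u_\rho^{-1}(\td S)}\big)\,d\rho\le CR\int_M|\Lambda^2dF|\le CRt. \]
So there are arbitrarily large $\rho$ for which the integrand is at most $Ct$. For large $\rho$, the sphere $u_\rho$ misses the disk $D^2\times\{0\}\subset\td S$ and has winding number $\pm1$ around its center.

Approximate $u_\rho$, uniformly and in $W^{1,2}$, by a smooth map $u$. The area bound persists over any given compact subset of the interior of $S$. Using the coarea formula again, choose $z_0$ as follows. If $\td S_0\subset\td S$ is the solid cylinder bounded by the lift of $T^2\times\{z_0\}$, then $u$ is transverse to $\partial\td S_0$, the part of $u$ in $\td S_0$ has area $\le At$, and the intersection circles have total length $\le2At/L$.

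The sphere has intersection number $\pm1$ with one half of the core line. Each component of $u^{-1}(\td S_0)$ stays on one side of $D^2\times\{0\}$. So some component has non-zero intersection number with the whole core, and hence some circle is non-contractible in $\partial\td S_0$. Take such a circle that is innermost on $S^2$. Cut $S^2$ along all circles, and let $\Omega$ be the piece adjacent to the chosen circle on the inside. All other boundary circles of $\Omega$ are contractible in $\partial\td S_0$. So $u(\partial\Omega)$ links the core. Therefore $u(\Omega)$ meets the core and lies in $\td S_0$. Project it to $M$.
\end{proof}

\section{The geometry at a late time}\label{sec:static}
\subsection{Setup}
If no finite cover of $M$ is a torus bundle, take $A$ from Proposition \ref{Prop:compress} and fix $\alpha>0$ with
\begin{equation}\label{eq:alpha}
(A+1+4\pi)(2\alpha)^{1/4}<4\pi.
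\end{equation}
Otherwise, pass to a finite cover so that $M$ is a torus bundle, and put $\alpha=\frac14$.

Assume that Proposition \ref{Prop:main} fails along a sequence $t_i\to\infty$. We work with the rescaled flows $t_i^{-1}g_{t_is}$, $s\in[\alpha,1]$. To avoid repeated passages to subsequences, we fix a non-principal ultrafilter and drop the index $i$. So a point $(x,s)$ is a sequence $(x_i,s_i)$, and likewise for subsets. A statement holds if it holds for almost all $i$. A quantity is \emph{bounded} if its ultralimit is finite, and \emph{infinitesimal} if its ultralimit is zero. Constants such as $w,\eps,D$ do not depend on $i$.

If every point of a region has some property, then for almost all $i$ the property holds throughout the region. This follows by choosing a counterexample for each $i$. Given a sequence of points indexed by $k$, we can also choose one index $i(k)$ for each $k$ at which finitely many given statements hold. We call the result a \emph{diagonal sequence}.

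A point is \emph{regular} if $\iota(x,s)$ is not infinitesimal. By assumption, some point at time $1$ is not regular. At regular points we have (\ref{eq:parabolic}), and (P4) leaves two possibilities:
\begin{enumerate}[label=(\roman*)]
\item $(\td M,\td x)$ converges to hyperbolic space. Then $\iota-\sqrt s$ is infinitesimal at bounded distance from $x$.
\item $M$ \emph{collapses} at $x$, i.e.\ some non-contractible loop at $x$ has infinitesimal length.
\end{enumerate}

\subsection{Bounded curvature at bounded distance}

\begin{Lemma}\label{Lem:bcbd}
For every $D$ there is $c(D)>0$ such that for every regular point $(x,s)$ we have $\iota\ge c(D)\iota(x,s)$ on $B(x,s,D\iota(x,s))$.
\end{Lemma}

\begin{proof}
We first show that if $z\in\td M$ is the center of a $10^{-3}$-neck of radius $r$, then every $\gamma\ne1$ moves $z$ by at least $r$. Suppose not. The orbit of $z$ under $\langle\gamma\rangle$ is unbounded, so some $\gamma^kz$ has distance between $100r$ and $101r$ from $z$. The central sphere $\Sigma$ and its image $\gamma^k\Sigma$ are then disjoint and parallel in the neck. So one of the compact regions that they bound in $\td M$ strictly contains the other. But these regions have equal volume.

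The lemma is clear in case (i), so suppose that $M$ collapses at $x$. Write $\iota=\iota(x,s)$. By (\ref{eq:parabolic}) and (P3), there is $K=K(D)>1$ such that all points of $B(\td x,s,(D+2)\iota)$ with $|{\Rm}|\ge K\iota^{-2}$ have canonical neighborhoods. It suffices to show that there are no such points, since a lower bound for the injectivity radius then follows.

Otherwise let $y$ be such a point nearest to $\td x$, and let $z$ be the center of a neck in its canonical neighborhood. Join $\td x$ to $y$ by a segment, and $y$ to $z$ within the canonical neighborhood. This path has bounded length, and the curvature is bounded on a neighborhood of it whose width is not infinitesimal. By volume comparison along the path, the injectivity radius of $M$ at the image of $z$ is infinitesimal. The radius of the neck is not. This contradicts the first paragraph.
\end{proof}

In particular, all points at bounded distance from a regular point are regular, and no surgery occurs there. Reversing the roles of the two points, we also get:
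\begin{equation}\label{eq:small}
\begin{gathered}
\text{For all $D,\eps$ there is $w>0$ such that $\iota\le\eps$ on $B(x,s,D)$}\\
\text{whenever $(x,s)$ is regular and $\iota(x,s)\le w$.}
\end{gathered}
\end{equation}

\subsection{A regular set that lies in no solid torus}
The following covering argument is in the spirit of \cite{Gro,BBBMP}.

\begin{Lemma}\label{Lem:anchor}
There is $w_0>0$ such that at each time $s$ there is a connected set $P_s\subset M$ with non-cyclic group on which $\iota\ge w_0$.
\end{Lemma}

\begin{proof}
Pass to a finite cover $M'$ in which all non-contractible loops are longer than $10$. Let $Y$ be the set of points $y$ with $\vol B(y,r)\ge r^3/10$ for all $r\le1$. By (P2) and (P1), $\iota$ has a uniform lower bound on $Y$. By Lemma \ref{Lem:bcbd}, we have $\iota\ge w_0$ on the $5$-neighborhood of $Y$, for a suitable $w_0$.

Choose a compact smooth domain $X\subset M'\setminus Y$ that contains all points at distance $\ge1$ from $Y$. Doubling $X$ at most doubles the volumes of balls. So Theorem \ref{Thm:Nab} applies to the double, after a slight smoothing of the metric. Restrict the resulting cover to $X$. Merge $M'\setminus X$ and all members that meet $\partial X$ into one set $U_0$. We obtain an open cover $U_0,\ldots,U_m$ of $M'$ of multiplicity at most $3$. The set $U_0$ lies in the $5$-neighborhood of $Y$, and all loops in the other sets are contractible in $M'$.

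It suffices to show that some component of $U_0$ has non-cyclic group. Suppose not. Cover $\td M$ by the components of the preimages of the $U_j$, and let $\mathcal N$ be the nerve. This is a complex of dimension at most $2$, on which $\Gamma'=\pi_1(M')$ acts. Stabilizers of vertices are trivial or infinite cyclic, and those of all other simplices are trivial. So $H_q(\operatorname{Stab}\sigma)=0$ whenever $q+\dim\sigma=3$. The spectral sequence of the action gives
\[ H_3\big((\mathcal N\times\td M)/\Gamma'\big)=0. \]
But a partition of unity defines an equivariant map $\td M\to\mathcal N$. Its graph is a section of the projection $(\mathcal N\times\td M)/\Gamma'\to M'$. This contradicts $H_3(M')\ne0$.
\end{proof}

\subsection{Tubes}

\begin{Definition}
Let $\iota=\iota(x,s)$. An \emph{$\eps$-tube} centered at $(x,s)$ is a region $T^2\times[-\iota/\eps,\iota/\eps]\subset M$, with $x$ on the central torus $T^2\times\{0\}$, such that:
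\begin{enumerate}
\item its metric is $\eps$-close to a flat product whose tori have diameter $\le2\iota$,
\item its group is infinite cyclic,
\item $B(\td x,s,\iota/\eps)\subset\td M$ is $\eps$-close to a ball in the flat $\IR^2\times S^1$, where $S^1$ has length $2\iota$.
\end{enumerate}
Closeness is measured in $C^{[1/\eps]}$ after rescaling to $\iota=1$.
\end{Definition}

\begin{Lemma}\label{Lem:tube}
For every $\eps>0$ there is $\eps'\in(0,\eps/10)$ with the following property. Let $(x,s)$ be regular with $\iota=\iota(x,s)\le\eps'$. Suppose that a minimizing segment in $M$ passes within $\iota/\eps$ of $x$, and that both its endpoints have distance $\ge\iota/\eps'$ from $x$. Then $(x,s)$ is the center of an $\eps$-tube.
\end{Lemma}

\begin{proof}
Take counterexamples with $\eps'\to0$. Since $\iota$ is small, $M$ collapses at these points. Pass to a diagonal sequence and rescale to $\iota=1$. We can arrange that there are deck transformations $\gamma_k\ne1$ whose displacement at the base point tends to $0$.

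By Lemma \ref{Lem:bcbd}, (\ref{eq:parabolic}) and (S1), the universal covers subconverge smoothly to a complete manifold $W$ with $\sec\ge0$. The deck groups subconverge to a closed group $H$ of isometries, and the manifolds $M$ to $W/H$. Each $\gamma_k$ has infinite order. So the $H$-orbit of the base point contains an unbounded connected set.

The segments converge to a line in $W/H$, which lifts to a line $\ell$ in $W$. So $W=\IR\times\Sigma$. Let $b$ be the first coordinate, normalized by $b(\ell(u))=u$. For $h\in H$ we have $d(h\ell(u),\ell(u'))\ge|u-u'|$. Letting $u'\to\pm\infty$ gives $b(h\ell(u))=u$. Hence $H$ preserves $b$ and acts only on $\Sigma$.

The surface $\Sigma$ has finite total curvature by the Cohn-Vossen inequality. Since the orbits are unbounded, it is flat. Being orientable and non-compact, it is a plane or a cylinder. The normalization $\iota=1$ forces a cylinder of circumference $2$, which proves (3). An unbounded connected orbit meets every cross-circle of the cylinder. So $\Sigma/H$ has diameter at most $1$, and $W/H=\IR\times\Sigma/H$.

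Now view $M$ at scales $R_k\to\infty$. If $R_k$ grows slowly enough, then the curvature and its derivatives stay bounded at these scales, and $M$ converges to a line. Theorem \ref{Thm:collapse}(b) provides a region $T^2\times I$. Back at scale $1$, its middle part satisfies (1). Its group contains $\gamma_k$, so it is non-trivial. The region is not $\pi_1$-injective, because at scale $R_k$ its universal cover does not collapse, whereas $\td M$ does. Since $\Gamma$ is torsion-free, (2) follows. So the points were not counterexamples for large $k$.
\end{proof}

\begin{Definition}
A regular point $(x,s)$ is a \emph{gate} if some minimizing segment, from a point of $P_s$ to a point at unbounded distance from $x$, passes within $3\iota(x,s)$ of $x$.
\end{Definition}

We have $d(x,P_s)\ge w_0-\iota(x,s)$. So by Lemma \ref{Lem:tube}, a gate is the center of an $\eps$-tube, where $\eps\to0$ as $\iota(x,s)\to0$. The segment is minimizing and the tori are small, so it runs through the tube once, from end to end. In particular it meets every torus of the tube. For the same reason, the constant $3$ in the definition may be replaced by any larger constant $C$, provided that $\iota(x,s)$ is small in terms of $C$.

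The central torus bounds a solid torus $S$. If $\iota(x,s)$ is small, then $P_s$ misses $\partial S$. Its group is not cyclic, so $P_s$ lies outside $S$. Hence the far endpoint of the segment lies in $S$, and
\begin{equation}\label{eq:long}
S\ \text{has unbounded diameter.}
\end{equation}

Gates exist. Join $P_1$ by a minimizing segment to a point that is not regular. For any $w\in(0,w_0)$, let $x_w$ be the first point on this segment with $\iota(x_w,1)=w$. By Lemma \ref{Lem:bcbd}, $(x_w,1)$ is a gate.

\section{Following a tube backwards in time}\label{sec:back}
\subsection{A short time-interval}

\begin{Lemma}\label{Lem:gate}
There are $\eps_1,\tau>0$ such that for every gate $(x,s)$ with $\iota=\iota(x,s)\le\eps_1$:
\begin{enumerate}[label=(\alph*)]
\item every point of $B(x,s,\iota/10)$ is a gate, with the same segment,
\item $(x,s')$ is a gate for all $s'\in[s-\tau\iota^2,s]\cap[\alpha,1]$.
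\end{enumerate}
\end{Lemma}

\begin{proof}
Part (a) holds because the segment meets every torus of the tube and $\iota(\cdot,s)$ is $1$-Lipschitz.

For (b), apply Lemma \ref{Lem:bcbd} and (\ref{eq:parabolic}) on $B(x,s,100\iota)$. For a small uniform $\tau$, this ball survives on $[s-\tau\iota^2,s]$, and its metric changes by at most one percent. At scale $\iota$, its derivatives with respect to the flat metric $g_{\rm flat}$ of the tube stay uniformly bounded. By (3), the volume of $B(\td x,s,100\iota)$ is far below the Euclidean one. So for a uniform $C$,
\[ \iota/C\le\iota(\cdot,s')\le C\iota\quad\text{on the central torus }\partial S. \]
In particular, if $\eps_1$ is small, then $P_{s'}$ misses $\partial S$ and so lies outside $S$.

\begin{Claim}
The solid torus $S$ has unbounded diameter at time $s'$.
\end{Claim}

Given the Claim, join $P_{s'}$ to a point of $S$ at unbounded distance from $x$. This segment crosses $\partial S$, so it passes within $3C\iota(x,s')$ of $x$. For small $\eps_1$, this makes $(x,s')$ a gate.

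Suppose that the Claim is false. Then all points of $S$ are regular at time $s'$. We will find a constant $\beta>0$ such that $\iota>\beta$ on $S\times[s',s]$. Then no surgery meets $S$ and its curvature stays bounded. So its diameter at time $s$ is bounded, contrary to (\ref{eq:long}).

Let $\beta$ be small, and suppose that there is a first time $s^*\in(s',s]$ at which $\min_S\iota=\beta$. Until then the flow on $S$ is smooth. Attach the outer collar $T^2\times[0,3\iota]$ to $S$. Using a fixed cutoff function on $T^2\times[\iota,2\iota]$, interpolate between the evolving metric and $g_{\rm flat}$. Take a cyclic cover of high degree, and double it along its boundary. We obtain a closed manifold with metrics $\hat g$ on $[s',s^*]$ such that
\[ \partial_s\hat g=-2\Ric+E,\qquad |E|\le C\iota^{-2}. \]
At time $s'$, its curvature is bounded and its injectivity radius is not infinitesimal. So Perelman's $\mu(\hat g_{s'},\theta)$ is bounded below for $\theta\le2$. None of these bounds depends on $\beta$.

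Let $dm=(4\pi\theta)^{-3/2}e^{-f}d{\vol}$ be a probability measure that evolves by the conjugate heat equation of $\hat g$, with $\partial_s\theta=-1$. Put $Z=\Ric+\nabla^2f-\frac1{2\theta}\hat g$. The variation formula for the entropy \cite[Sections 1, 3]{Per1} gives
\[ \frac d{ds}\mathcal W=\int\big(2\theta|Z|^2-\theta\langle E,Z\rangle\big)\,dm\ge-\frac\theta8\sup|E|^2. \]
So $\mu(\hat g_{s^*},r^2)$ is bounded below for $r\le1$. As in \cite[4.1]{Per1}, there is $\kappa>0$, independent of $\beta$, with the following property at time $s^*$: every ball of radius $r\le1$ on which $|{\Rm}|\le r^{-2}$ has volume at least $\kappa r^3$.

Choose $\eps$ small in terms of $\kappa$, and take $\eps'$ from Lemma \ref{Lem:tube}. Fix a constant $\beta_1>0$ with $\beta_1\le\eps'\iota/(2C)$. Suppose that $\beta<c(1/\eps')\beta_1$. At time $s^*$, take a shortest segment from $\partial S$ to a point of $S$ where $\iota=\beta$. It contains a point $y$ with $\iota(y,s^*)=\beta_1$. Both endpoints have distance at least $\beta_1/\eps'$ from $y$: the first because $\iota$ is $1$-Lipschitz, the second by Lemma \ref{Lem:bcbd}.

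So $y$ is the center of an $\eps$-tube inside $S$. By (3), the ball of radius $r=\eps^{-1/3}\beta_1$ around $\td y$ has $|{\Rm}|\le r^{-2}$ and volume $O(\eps^{1/3})r^3$. The same then holds in the cyclic cover, which contradicts the choice of $\eps$. So $s^*$ does not exist for such $\beta$.
\end{proof}

\subsection{The whole time-interval}

\begin{Proposition}\label{Prop:back}
There are $K<\infty$ and a function $D(w)$, with $D(w)\to\infty$ as $w\to0$, such that the following holds for small $w$. The point $x=x_w$ survives back to time $\alpha$. For each $s\in[\alpha,1]$, all points of $B(x,s,D(w))$ are gates with a common segment, and they satisfy
\[ \iota\le\frac1{D(w)},\qquad|{\Rm}|\le\frac1{s-\alpha}+K. \]
\end{Proposition}

\begin{proof}
Let $s_0\ge\alpha$ be minimal such that $x$ survives on $[s_0,1]$ and
\[ w^2\le\iota(x,s)\le w^{1/2}\qquad\text{for all }s\in[s_0,1]. \]
By a bounded number of applications of Lemma \ref{Lem:gate}(b), all these points $(x,s)$ are gates. By (\ref{eq:small}) we can choose $D=D(w)\to\infty$ such that $\iota\le1/D$ on $B(x,s,D+4)$. On these balls $\iota$ is not infinitesimal. So by a bounded number of applications of Lemma \ref{Lem:gate}(a), they consist of gates with a common segment $\sigma_s$. Its endpoints lie outside the ball.

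\emph{Step 1: the curvature bound.} Put $\eta=1/32$. We claim that for some $K$ and all small $w$,
\begin{equation}\label{eq:uniform}
|{\Rm}|\le\frac\eta{s-s_0}+K\quad\text{on }B(x,s,D),\quad s\in(s_0,1].
\end{equation}
Otherwise take a diagonal sequence of counterexamples with $K\to\infty$ and $w\to0$. We pick points as in \cite[10.1]{Per1}. Let $(y,s)$ violate the inequality, and put $Q=|{\Rm}|(y,s)$. If there is a violating point $(y',s')$ with
\[ s'\le s,\quad d_{s'}(x,y')\le d_s(x,y)+(K/Q)^{1/2},\quad|{\Rm}|(y',s')>4Q, \]
then replace $(y,s)$ by it. The distance to $x$ increases by at most $2$ in total. The process stops because the curvature is finite on the region considered.

For $s'\ge s-\eta/(2Q)$, the non-violating points have $|{\Rm}|\le2Q$. Together with the distance distortion estimate \cite[8.3(b)]{Per1}, this gives
\[ |{\Rm}|\le4Q\quad\text{on}\quad P\big(y,s,\tfrac1{10}(K/Q)^{1/2},-\eta/(2Q)\big). \]
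Rescale the time-$s$ metrics by $Q\to\infty$. The curvature and its derivatives are then bounded at bounded distance from $y$.

The point $y$ is the center of an $\eps$-tube with $\eps\to0$. So $Q\iota^2(y,s)\to0$, and by (3) the rescaled $\td M$ collapses at $\td y$. Hence the rescaled $\iota$ tends to $0$ uniformly at bounded distance from $y$. All these points lie within $3\iota$ of $\sigma_s$, so the rescaled manifolds $(M,y)$ converge to a line.

Theorem \ref{Thm:collapse}(b) yields a limit metric $dz^2+G(z)$ on $\IR^2\times\IR$ with $|{\Rm}|=1$ at the origin. By (S1), it has $\sec\ge0$. The mean curvature $h$ and the second fundamental form $I\!I$ of the level planes satisfy
\[ h'=-|I\!I|^2-\Ric(\partial_z,\partial_z)\le-h^2/2 \]
on all of $\IR$. So $h=0$, and then $I\!I=0$. Hence $G$ is constant and the limit is flat, a contradiction.

\emph{Step 2: $s_0=\alpha$.} By (3), $\inj(\td x,s)$ lies between $\iota(x,s)$ and $2\iota(x,s)$, and it is far below the conjugate radius. So it is half the length of a shortest geodesic loop at $\td x$, and such loops vary smoothly with $s$. On them we also have $|{\Rm}|\le\iota^{-2}(x,s)\le w^{-4}$. The first variation formula gives
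\[ \big|\partial_s\log\inj(\td x,s)\big|\le2\min\Big\{\frac\eta{s-s_0}+K,\ w^{-4}\Big\}. \]
Integrating, we find
\[ \Big|\log\frac{\iota(x,s_0)}w\Big|\le\frac14\log\frac1w+2K+4. \]
For small $w$, this puts $\iota(x,s_0)$ strictly between $w^2$ and $w^{1/2}$. By (\ref{eq:parabolic}) and the minimality of $s_0$, we conclude that $s_0=\alpha$.
\end{proof}

\section{Proof of the main result}\label{sec:proof}
We now derive a contradiction in both cases. This proves Proposition \ref{Prop:main}, and with it Theorem \ref{Thm:main}.

\subsection{Manifolds that are not covered by torus bundles}
Let $w\to0$ in Proposition \ref{Prop:back} and pass to a diagonal sequence. Put $s_1=2\alpha$. During $[s_1,1]$, the curvature and its derivatives are uniformly bounded on balls around $x$ whose radii tend to infinity. At time $s_1$, the pointed manifolds $(M,x)$ converge to a line.

Fix a large $L$. Theorem \ref{Thm:collapse}(b) gives a region $T^2\times[-2L,2L]$ around $x$. In the limit metric on $\IR^2\times\IR$, the level planes have second fundamental form bounded independently of $L$, by the Riccati equation. The region contains the central torus of a tube, and $\td M$ collapses at $\td x$. So, as in Lemma \ref{Lem:tube}, its group is infinite cyclic. Hence $T^2\times\{0\}$ bounds a $\pi_1$-injective solid torus, which contains one half of the region.

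Apply Proposition \ref{Prop:compress}, rescaled, to a part of length $L$ of that half. We obtain a planar domain of area at most $As_1$. Its boundary has length at most $2As_1/L$ and lies in a torus whose metric is close to a flat one. Fill in the contractible boundary circles within this torus. Homotope the remaining circle, with one point fixed, to a closed geodesic $\gamma$ of the flat metric. Lifting to $\IR^2$ shows that all this adds area $O(L^{-2})$. So for large $L$,
\[ \cA_{s_1}(\gamma)\le(A+1)s_1. \]

The loop $\gamma$ is immersed, has length $O(L^{-1})$, and has geodesic curvature $O(1)$ in $M$. It survives until time $1$. Since $\Ric$ and $\nabla\Ric$ are bounded along it, these estimates persist on $[s_1,1]$, with constants independent of $L$. So for large $L$ we have $\int_\gamma|k|\le\pi$ throughout. By Lemma \ref{Lem:disk} and (S3), the function
\[ s^{-3/4}\big(\cA_s(\gamma)+4\pi s\big) \]
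is non-increasing on $[s_1,1]$. Hence $4\pi\le(A+1+4\pi)s_1^{1/4}$. This contradicts (\ref{eq:alpha}).

\subsection{Torus bundles}
Here we work only at time $1$.

\begin{Claim}
At every regular point, the pointed limit of $M$ is a line or a half-line.
\end{Claim}

\begin{proof}
The limit is non-compact, because some point is not regular. It is not $3$ dimensional, by (P4) and because $\Gamma$ is solvable. Suppose that it is $2$ dimensional. By Theorem \ref{Thm:collapse}(a), $M$ contains a solid torus $S$ that fibers over a fixed disk $\Delta$. The fibers are non-contractible in $M$, since $\td M$ does not collapse.

Let $n$ be an odd prime. Multiplication by $n$ on the torus fibers of $M$ defines a cover $M_n\to M$ of degree $n^2$, with $M_n$ diffeomorphic to $M$. Each element of $\Gamma$ permutes the sheets $(\IZ/n)^2$ by an affine map with linear part in $SL_2(\IZ/n)$. Such a map has a fixed point or is unipotent, so its order is at most $2n$. Hence the preimage of $S$ has at least $n/2$ components. Each of them fibers over $\Delta$.

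Proposition \ref{Prop:skeleton}, applied to the lifted flow, gives $f:V\to M_n$ of area less than $13N$. Here $N$ does not depend on $n$. The image of $f$ meets every non-contractible embedded circle $c$. Indeed, $M_n\setminus c$ is irreducible, so it has $\pi_2=0$. If $f$ missed $c$, it would therefore extend to a map $M_n\to M_n\setminus c$. As a map to $M_n$, this extension would be homotopic to the identity without being surjective.

So in each of the components, the image of $f$ projects onto $\Delta$. This gives $13N\ge c'n\area\Delta$, with $c'>0$ independent of $n$. For large $n$ this is false.
\end{proof}

Fix a small $w$. Let $Z$ be the union of $P_1$ and the segment from $P_1$ to $x_w$. It is connected, and $\iota\ge w$ on it. By the Claim, for almost all $i$ the description of Theorem \ref{Thm:collapse}(b) holds on the $10$-ball around every point of $Z$. Fix such an $i$. The tori of overlapping product regions, including the tube at $x_w$, are parallel, since each lies in a product neighborhood of the other.

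Start with the solid torus $S$ bounded by the central torus at $x_w$. As long as $\partial S$ meets $Z$, consider the region just outside $\partial S$. It cannot close up in a solid torus or a twisted interval bundle. If it did, $\Gamma$ would be a quotient of $\IZ$ or of the Klein bottle group, which is false for a torus bundle. So there is a product region of length $2$ outside $\partial S$, and we add its first half to $S$.

Since $M$ is compact, this process stops. We end with a solid torus that contains $x_w$ and whose boundary misses $Z$. It therefore contains $Z$, and in particular $P_1$. This contradicts Lemma \ref{Lem:anchor} and finishes the proof of Theorem \ref{Thm:main}. \qed

\end{document}
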